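\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Lyapunov regularity for piecewise affine maps]{Lyapunov regularity and SRB measures for invertible piecewise affine maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which an injective piecewise affine hyperbolic map can have a Lyapunov irregular set of positive Lebesgue measure.
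If the stable dimension is at least two, almost every point can be irregular.
If it is one, then, whatever the unstable dimension, almost every point is Lyapunov regular and lies in the basin of one of finitely many SRB measures, each exponentially mixing up to a period.
Nothing is assumed about the complexity or the position of the discontinuities.
In the plane we also dispense with hyperbolicity: for every injective piecewise affine map, almost every point with a positive upper exponent is Lyapunov regular and lies in the basin of an SRB measure.
\end{abstract}

\maketitle

\section{Introduction}

A map $F$ is commonly declared chaotic when a computed Lyapunov exponent comes out positive.
Such a computation presupposes the existence of the limit
\begin{equation}\label{e_lim}
\lim_{n\to\infty}\frac1n\log\|DF^n(x)v\|.
\end{equation}
We call $x$ \emph{Lyapunov regular} if this limit exists for every $v\neq0$, and \emph{Lyapunov irregular} otherwise.
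By Oseledets' theorem \cite{os}, invariant probability measures do not see irregular points.
For a dissipative map this says little about an initial point chosen at random.
One therefore asks whether the irregular points can form an \emph{observable} set, that is, a set of positive Lebesgue measure.

Observable irregular sets of surface diffeomorphisms were found by Ott and Yorke \cite{oy} and by Kiriki, Li, Nakano and Soma \cite{klns,klns2}.
Nakano, Soma and Yamamoto \cite{nsy} obtained them with positive lower exponents, for planar piecewise $\mathcal C^r$ expanding maps with $r<\infty$.
Their maps derive from one of Tsujii \cite{tj}, in which the discontinuities cut an open set faster than the derivative expands it.
They also excluded the phenomenon for planar piecewise analytic expanding maps, using \cite{bu,tj_C}.
For piecewise affine expanding maps, Tsujii \cite{tj_I} proved that expansion defeats cutting in every dimension.

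Less is known about the invertible counterparts of these maps, which contract in some direction, such as the Lozi and Belykh maps.
Their theory, developed in \cite{pe,sa,y1,ch,dl,bg}, \emph{assumes} that hyperbolicity defeats cutting.
The assumption is a bound on recurrence to the discontinuities or on the number of them meeting at a point, usually together with transversality to a cone field.
As far as we know, no unconditional theorem like that of \cite{tj_I} has been available, even for piecewise affine maps of the plane.
In this paper we find exactly when such a theorem holds.

A piecewise affine map is \emph{hyperbolic of type $(u,s)$} if it expands a $u$-dimensional cone and its inverse branches expand a complementary $s$-dimensional cone; see Subsection \ref{ss_def} for the definitions.
We write $D_\infty$ for the set of points all of whose forward iterates are defined.
For a self-map this set has full measure.
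We begin with the negative result, which is the easier one.

\begin{mtheorem}\label{thm_A}
For any $u\geq1$ and $s\geq2$ there is an injective piecewise affine hyperbolic self-map of $[0,1]^{u+s}$, of type $(u,s)$, such that for Lebesgue-almost every $x$ the limit \eqref{e_lim} exists for no $v\neq0$ and the empirical measures of $x$ diverge.
For $s=1$ there is a non-injective map with the same properties.
\end{mtheorem}

Our main theorem says that the remaining case is entirely different.

\begin{mtheorem}\label{thm_B}
Let $F$ be any injective piecewise affine hyperbolic map of type $(u,1)$, where $u\geq1$.
Then $F$ has finitely many SRB measures $\mu_1,\dots,\mu_q$ with the following properties.
\begin{enumerate}[$\bullet$]
\item
Lebesgue-almost every point of $D_\infty$ is Lyapunov regular and belongs to the basin of some $\mu_i$.
\item
Each $\mu_i$ has the form $p^{-1}\sum_{j=0}^{p-1}F^j_*\mu_i'$, where $\mu_i'$ is $F^p$-invariant and $(F^p,\mu_i')$ has exponential decay of correlations for H\"older observables.
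\end{enumerate}
\end{mtheorem}

\begin{remark}[Relation to expanding maps]
A piecewise expanding map of $\R^u$ becomes an injective map of type $(u,1)$ when one contracting coordinate is added as in \eqref{e_stack}.
Theorem \ref{thm_B} therefore contains the existence and finiteness of ergodic absolutely continuous invariant measures proved in \cite{tj_I}.
The same construction applied to the maps of \cite{nsy} shows that ``affine'' cannot be replaced by ``$\mathcal C^r$'' for any finite $r$.
\end{remark}

In the plane no cones are needed.
The next theorem is the piecewise affine counterpart of Burguet's theorem \cite{bur} on $\mathcal C^\infty$ surface diffeomorphisms.

\begin{mtheorem}\label{thm_C}
Let $F$ be any injective piecewise affine map in $\R^2$ and let $\chi>0$.
There are finitely many SRB measures such that Lebesgue-almost every $x\in D_\infty$ with
$\limsup_{n}\frac1n\log\|DF^n(x)\|>\chi$
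is Lyapunov regular and belongs to the basin of one of them.
\end{mtheorem}

This applies, for example, to the bounded orbits of the Lozi map $(y,z)\mapsto(1-a|y|+bz,y)$ for all $a$ and all $b\neq0$.
By Theorem \ref{thm_A}, it fails in dimension three and it fails without injectivity.

The main step towards Theorem \ref{thm_B} is Proposition \ref{p_key}.
An orbit infinitesimally close to the discontinuities determines a flag of subspaces, and its itinerary can be read from a smooth dynamics on a product of spheres.
According to where the negative exponent sits in the flag, we count itineraries either forwards, as in Ruelle's inequality, or backwards along a line.
Differences of exponents were used to bound the complexity at a point in \cite{bu97,kr}, and integration along stable curves is the basis of \cite{dl}.
The passage from Proposition \ref{p_key} to a tower is in the spirit of \cite{bm,cl}.
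The proof of Theorem \ref{thm_C} follows the general plan of \cite{bur} and obtains stable segments from positive entropy, as Buzzi \cite{bu09} did for piecewise affine homeomorphisms.

\section{Piecewise affine maps and their chains}

\subsection{Piecewise affine maps}\label{ss_def}

Let $P_a$ $(a\in\cA)$ be finitely many disjoint, non-empty, bounded, open convex polytopes in $\R^d$.
Let $F_a$ be invertible affine maps of $\R^d$, with linear parts $L_a$.
The map $F$ equal to $F_a$ on $P_a$ is called \emph{piecewise affine}.
It is injective when the sets $F_a(P_a)$ are disjoint.
It is a \emph{self-map} of $D=\bigcup\overline P_a$ when they lie in $D$; in general we allow orbits to escape.

Write $x=(y,z)\in\R^u\times\R^s$ and $|x|=\max\{|y|,|z|\}$, with Euclidean norms on the factors.
Put $C^u=\{|z|\leq|y|\}$ and $C^s=\{|y|\leq|z|\}$.
We call $F$ \emph{hyperbolic of type $(u,s)$} if there is $\lambda>1$ such that, for all $a$,
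\begin{align*}
L_aC^u&\subset C^u, & |L_av|&\geq\lambda|v|\quad(v\in C^u),\\
L_a^{-1}C^s&\subset C^s, & |L_a^{-1}v|&\geq\lambda|v|\quad(v\in C^s).
\end{align*}

An \emph{SRB measure} is an ergodic invariant probability measure on $D_\infty$, with exponents of both signs and none equal to zero, which is an average of measures absolutely continuous on unstable affine subspaces.
The \emph{basin} of $\mu$ consists of the points whose empirical measures converge weakly to $\mu$.
We denote by $B(\mu)$ the set of Lyapunov regular points in the basin.

Any $F$ has an injective extension.
Number the letters $0,\dots,|\cA|-1$, choose $c_a>1$, and put
\begin{equation}\label{e_stack}
F^\sharp(x,z')=\Bigl(F_a(x),\frac{a+z'/c_a}{|\cA|}\Bigr)\quad\text{on } P_a\times(0,1).
\end{equation}

\subsection{Chains and orbits}

For a word $w=w_0\cdots w_{n-1}$ let $F_w=F_{w_{n-1}}\circ\dots\circ F_{w_0}$, with linear part $L_w$.
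A \emph{chain} following $w$ is a sequence $x_t=(y_t,z_t)$, $0\leq t\leq n$, with $x_{t+1}=F_{w_t}(x_t)$.
It is an \emph{orbit} of length $n$ if $x_t\in P_{w_t}$ for $0\leq t<n$.
The initial points of these orbits form an open convex set $P_w$.
We use the same terms for other intervals of time.

Suppose that $F$ is hyperbolic.
Fix $R\geq1$ such that all $P_a$ and $F_a(P_a)$ lie in $\{|x|\leq R\}$ and $|F_a^{\pm1}(0)|\leq(\lambda-1)R$.
A chain is \emph{bounded} if $|x_t|\leq R$ for all $t$.
In particular, orbits are bounded.

\begin{lemma}\label{l_chain}
Two chains following a word $w$ of length $n$ satisfy
\[
|x_t-x_t'|\leq\max\{\lambda^{-t}|z_0-z_0'|,\ \lambda^{t-n}|y_n-y_n'|\}.
\]
Exactly one chain following $w$ has prescribed $z_0$ and $y_n$, and it is bounded if $|z_0|,|y_n|\leq R$.
\end{lemma}

\begin{proof}
The vector $x_t-x_t'$ lies in $C^u$ or in $C^s$.
Iterating it forwards or backwards accordingly gives the inequality.
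So the affine map $x_0\mapsto(z_0,y_n)$ is bijective.
Let $M=|x_t|$ be the largest norm in the chain.
If $x_t\in C^u$, then either $t=n$ and $M=|y_n|$, or $M\geq|x_{t+1}|\geq\lambda M-(\lambda-1)R$.
In both cases $M\leq R$.
The case $x_t\in C^s$ is symmetric.
\end{proof}

Thus two bounded chains following $w$ satisfy
\begin{equation}\label{e_close}
|x_t-x_t'|\leq2R\lambda^{-\min\{t,n-t\}},
\end{equation}
and each $\omega\in\cA^\Z$ is followed by a unique bounded chain.
Its point at time $0$ is denoted by $\pi(\omega)$.

Let $J_w\geq\lambda^n$ be the absolute Jacobian of $y_0\mapsto y_n$ for fixed $z_0$.
Let $Y_w$ be the set of $y_0$ for which the chain following $w$ from $(y_0,0)$ has $|y_n|\leq1$.
These chains are bounded, and the volume of $Y_w$ is a constant times $J_w^{-1}$.

\subsection{Sums along stable lines}

Suppose now that $s=1$.
We have $L_a^{-1}C^s\cap C^u=\{0\}$, since a vector $v$ in this set satisfies $|v|\geq\lambda|L_av|\geq\lambda^2|v|$.
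Hence $L_a^{-1}$ strictly contracts the Hilbert metric on the ball of directions in $C^s$.
For $\omega=\omega_0\omega_1\cdots$, the cones $L^{-1}_{\omega_{[0,n)}}C^s$ therefore shrink exponentially to a line, spanned by a unit vector $e(\omega)$.
The function
\[
\varphi(\omega)=\log|\det L_{\omega_0}|-\log|L_{\omega_0}e(\omega)|
\]
is H\"older continuous on the one-sided shift.
Cramer's rule gives $J_w=|\det L_w|\,|L_w^{-1}(0,1)|$.
By the same contraction, the numbers $|L_w^{-1}v|$ for unit vectors $v\in C^s$ are uniformly comparable.
Writing $\sigma$ for the shift, we obtain
\begin{equation}\label{e_J}
J_{\omega_{[0,n)}}\asymp\exp\sum_{t=0}^{n-1}\varphi(\sigma^t\omega),\qquad J_{vw}\asymp J_vJ_w .
\end{equation}

A \emph{stable line} is an affine line with direction in $C^s$.
For a set $\cB$ of orbits of length $n$, define
\[
Z(\cB)=\sup_{\gamma}\sum\bigl\{J_w^{-1} : \text{some orbit in $\cB$ follows $w$ and ends on $\gamma$}\bigr\},
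\]
where $\gamma$ runs over stable lines and each word is counted once.
We write $Z_n$ when $\cB$ contains all orbits of length $n$.
The function $Z$ is subadditive.
If $\cB\cB'$ denotes the set of concatenations, then for some $C_1\geq1$
\begin{equation}\label{e_Z}
Z(\cB\cB')\leq C_1Z(\cB)Z(\cB'),\qquad \Leb\{x_0:(x_t)\in\cB\}\leq C_1Z(\cB).
\end{equation}
The first inequality follows from \eqref{e_J}, because $F_w^{-1}\gamma$ is again a stable line.
For the second, with $\cB$ measurable, use $dx_0=J_w^{-1}dz_0\,dy_n$ on $P_w$ and sum over $w$ for fixed $y_n$.

\section{Hyperbolic maps with observable irregular sets}

We realize an orbit of an interval exchange by a piecewise affine contraction.
This device is known; see Pires \cite{pi}.

\begin{proof}[Proof of Theorem \ref{thm_A}]
By \cite{kn} there is a minimal interval exchange $T$ of $[0,1)$ with two distinct ergodic probability measures.
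Both are non-atomic and have full support.
Choose an interval $I$ and a continuous function $\psi$ on $[0,1]$, each of which distinguishes them.
The typical points of either measure are dense, and all Birkhoff sums of $1_I$ and $\psi$ are continuous at these points.
By Baire's theorem there is a point $p$ at which the Birkhoff averages of both functions diverge, and whose orbit avoids $\partial I$ and the endpoints of the exchanged intervals.

For $n\geq0$ put $p_n=T^np$, and let $c_n=4$ if $p_n\in I$ and $c_n=2$ otherwise.
Define $l_n>0$ by $l_{n+1}=l_n/c_n$ and $\sum l_n=1$.
Let $Q_n$ be the open interval of length $l_n$ with left endpoint $q_n=\sum_{p_m<p_n}l_m$.
These intervals are disjoint and fill $[0,1]$ up to a null set.

Cut $[0,1)$ at the discontinuities of $T$, at $\partial I$ and at $T^{-1}p$.
Let $\Delta$ be one of the resulting open intervals, and $c$ the common value of $c_n$ for $p_n\in\Delta$.
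Then $T$ is an increasing bijection from $\{p_n\}\cap\Delta$ to $\{p_n\}\cap T\Delta$.
Hence $q_{m+1}-q_{n+1}=(q_m-q_n)/c$ whenever $p_m,p_n\in\Delta$.
So one affine map of slope $1/c$ sends $Q_n$ onto $Q_{n+1}$ for all $p_n\in\Delta$.
These maps define a piecewise affine self-map $g$ of $[0,1]$, with slope $1/c(z)$ at $z$.

The map $G(y,z)=(c(z)y\bmod\Z^u,\ g(z))$ is hyperbolic of type $(u,1)$.
Apply \eqref{e_stack} to it $s-1$ times, with $c_a$ the value of $c$ on the piece $a$.
The resulting map $F$ has type $(u,s)$ and is injective if $s\geq2$.
For almost every point, $z$ lies in some $Q_j$.
With $\Gamma_n=c_j\cdots c_{j+n-1}$, the matrix $DF^n$ is then diagonal with entries among $\Gamma_n$, $\Gamma_n^{-1}$ and $|\cA|^{-n}\Gamma_n^{-1}$.
For $v\neq0$, the norm $\|DF^nv\|$ is comparable to one of these three sequences, and $\frac1n\log\Gamma_n$ diverges.
Finally, the non-decreasing function $h$ with $h(Q_n)=\{p_n\}$ is continuous, since the $p_n$ are dense.
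The Birkhoff averages of $\psi(h(z))$ diverge.
\end{proof}

In this construction some discontinuities are parallel to the unstable direction.
The next example shows that Theorem \ref{thm_B} also fails for $s=2$ through transverse cutting.
It is a variant of the contraction with positive entropy in \cite{kr2}.

\begin{example}\label{ex}
Cut the triangle $\{0<y<z<1\}$ along $y=z/2$, and map the two halves by $\frac34(2y,z)$ and $\frac34(2y-z,z)$.
After the coordinate $y$ is multiplied by a small constant, this map is hyperbolic of type $(1,1)$.
Yet every orbit tends to the origin.
Its extension \eqref{e_stack} is injective of type $(1,2)$ and has no SRB measure.
\end{example}

\section{Hyperbolic maps without observable irregular sets}

In this section $F$ is injective and hyperbolic of type $(u,1)$.
For an orbit following $w$, put $\rho_t=\mathrm{dist}(x_t,\partial P_{w_t})$, and call $t$ an \emph{$r$-visit} if $\rho_t\leq r$.
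Theorem \ref{thm_B} rests on the following estimate.

\begin{prop}\label{p_key}
For each $\eta>0$ there are $r,C>0$ such that, for all $n$ and $k\geq0$,
\[
Z\bigl(\{\text{orbits of length $n$ with at least $k$ $r$-visits}\}\bigr)\leq Ce^{\eta n}\lambda^{-k}.
\]
In particular, $Z_n\leq e^{o(n)}$.
\end{prop}

\subsection{Flags of limit orbits}

Put $\hat x=(x,1)\in\R^{d+1}$, and let $\hat F_a$ be the linear map with $\hat F_a\hat x=\widehat{F_a(x)}$.
We identify an affine function $g$ with the vector such that $g(x)=\langle g,\hat x\rangle$.
Write $P_a=\{g_{a,1}>0,\dots,g_{a,p}>0\}$.
These functions span $\R^{d+1}$, because $P_a$ is bounded.

Consider a flag $V$ of subspaces $\R^{d+1}=V_1\supsetneq\dots\supsetneq V_b\supsetneq V_{b+1}=0$.
Set $\iota(V)=0$ if $b=1$ and $\iota(V)=1$ otherwise.
Let $E_j$ be the orthogonal complement of $V_{j+1}$ in $V_j$.
Let $M_V$ be the product of the unit spheres of $E_1,\dots,E_b$, with the Euclidean distance.
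If $\hat x$ has non-zero projections to all $E_j$, their normalizations form a point $\Lambda_V(x)\in M_V$.
Along a line, each component of $\Lambda_V$ has total variation at most $\pi$.
Hence
\begin{equation}\label{e_line}
\text{$\Lambda_V(\gamma)$ is covered by $1+C/\delta$ sets of diameter $\leq\delta$}
\end{equation}
for all lines $\gamma$ and all $\delta>0$, with $C$ depending only on $d$.

Let $aV$ be the flag of the spaces $\{g\circ F_a^{-1}:g\in V_j\}$.
The map $\hat F_a$ carries $V_{j+1}^\perp=E_1\oplus\dots\oplus E_j$ onto the corresponding space of $aV$.
It is therefore block triangular, and its diagonal blocks $B_j$ define a diffeomorphism
\[
f_a:M_V\to M_{aV},\qquad (\ell_j)_j\mapsto(B_j\ell_j/\|B_j\ell_j\|)_j .
\]
Compositions of these maps are denoted by $f_w$.
Since $\|B_j^{\pm1}\|\leq\|\hat F_a^{\pm1}\|$, the maps $f_a^{\pm1}$ have $\mathcal C^2$ bounds independent of $V$.

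We next compactify the set of orbits.
Let $\mathcal I=\Z\times\{1,\dots,p\}$ and
\[
\mathcal X=(\cA\cup\{*\})^\Z\times[0,\infty]^{\mathcal I\times\mathcal I},
\]
a compact metrizable space on which time translation $\sigma$ acts.
We regard an orbit, defined on any finite interval of time, as a point of $\mathcal X$.
Its coordinates are its letters $\omega_t$ and the ratios $g_{\omega_t,k}(x_t)/g_{\omega_{t'},k'}(x_{t'})$; undefined letters are set to $*$ and undefined ratios to $1$.
Let $\Omega$ be the set of limits of orbits that contain no $*$.
It is compact and invariant.
The letters of $\xi\in\Omega$ are denoted by $\omega_t$.

\begin{lemma}\label{l_flag}
To each $\xi\in\Omega$ one can assign measurably a flag $V(\xi)$ from a fixed countable set, a point $\ell(\xi)\in M_{V(\xi)}$ and numbers $\delta_n(\xi)>0$, so that the following hold.
\begin{enumerate}[\rm(1)]
\item
$V(\sigma\xi)=\omega_0V(\xi)$ and $\ell(\sigma\xi)=f_{\omega_0}(\ell(\xi))$.
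\item
If orbits with time-zero points $x^{(m)}$ converge to $\xi$, then $\Lambda_{V(\xi)}(x^{(m)})\to\ell(\xi)$.
If moreover $\iota(V(\xi))=0$, then $x^{(m)}$ converges to a point of $P_{\omega_0}$.
\item
If $\xi'\in\Omega$ has the same flag as $\xi$ and $\|\ell(\xi')-\ell(\xi)\|<\delta_n(\xi)$, then $\xi$ and $\xi'$ have the same letters on $[-n,n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i=(t,k)\in\mathcal I$, let $g_i$ be the affine function $x_0\mapsto g_{\omega_t,k}(x_t)$, where $(x_t)$ is the chain following $\omega$.
All these functions belong to a countable set independent of $\xi$.
Take $x^{(m)}$ as in (2).
For each $i$ we have $g_i(x^{(m)})>0$ for large $m$, and the ratios of these numbers converge to the coordinates of $\xi$.

Start with $V_1=\R^{d+1}$.
Suppose that $V_j\neq0$ has a basis made of some of the $g_i$.
One basis element is such that the limiting ratios of the others to it are finite.
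Hence the normalized projection of $\hat x^{(m)}$ to $V_j$ converges to a unit vector $\ell_j$ that depends only on $\xi$.
Let $V_{j+1}$ be the span of those $g_i\in V_j$ which are orthogonal to $\ell_j$.
Then $V_{j+1}\neq V_j$ and $\ell_j\in E_j$.
This defines $V(\xi)$ and $\ell(\xi)$ measurably, and
\begin{equation}\label{e_pos}
\langle g_i,\ell_j\rangle>0\quad\text{whenever } g_i\in V_j\setminus V_{j+1}.
\end{equation}
Passing to $\sigma\xi$ replaces the $g_i$ by the $g_i\circ F_{\omega_0}^{-1}$ and $x^{(m)}$ by $F_{\omega_0}(x^{(m)})$, which gives (1).
Assertion (2) follows from the construction and \eqref{e_pos}.

Let $\delta_n(\xi)$ be the least of the numbers $\langle g_i,\ell_j\rangle/\|g_i\|$ in \eqref{e_pos} with $i=(t,k)$ and $-n\leq t<n$.
For $\xi'$ as in (3), these inequalities persist with $\ell_j(\xi')$ in place of $\ell_j$.
Hence these $g_i$ are positive at the time-zero point $x'$ of every orbit sufficiently close to $\xi'$.
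This means that $x'\in P_{\omega_{[0,n)}}$ and $x'\in F^n(P_{\omega_{[-n,0)}})$.
The first relation determines the next $n$ letters of that orbit.
Since $F$ is injective, the second determines the previous $n$.
\end{proof}

For an ergodic measure $\nu$ on $\Omega$, the number $\iota=\iota(V(\xi))$ is almost surely constant.
Put
\[
\kappa_\nu=\int\varphi\,d\nu-\iota\log\lambda\ \geq0.
\]
The next lemma is where one stable dimension is essential.

\begin{lemma}\label{l_exp}
The cocycle $Df_{\omega_0}(\ell(\xi))$ over $\nu$ has at least one of the following properties.
\begin{enumerate}
\item[$(+)$] The sum of its positive Lyapunov exponents is at most $\kappa_\nu$.
\item[$(-)$] All its Lyapunov exponents are at least $-\kappa_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cocycle $\hat F_{\omega_0}$ has exponents $\chi_1\geq\dots\geq\chi_u\geq\log\lambda$, a simple exponent $0$ and a simple exponent $\chi_-<0$.
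Moreover $\int\varphi\,d\nu=\chi_1+\dots+\chi_u$.
By Lemma \ref{l_flag}(1), the cocycle is block triangular in measurable orthonormal frames.
The diagonal blocks are the scalars $\|B_j\ell_j\|$ and the maps $\overline B_j$ induced on $E_j/\R\ell_j$.
Its spectrum is the union, with multiplicity, of the spectra of these blocks.

Let $\theta_j$ be the exponent of $\|B_j\ell_j\|$.
We have $\theta_1=0$, because $\ell_1$ is proportional to $\widehat{\pi(\omega)}$ and this chain is bounded.
The derivative of $f_{\omega_0}$ is the direct sum of the maps $\overline B_j/\|B_j\ell_j\|$.
Its exponents are thus the numbers $\chi-\theta_j$, where $\chi$ is an exponent of $\overline B_j$.

If no $\theta_j$ equals $\chi_-$, then $\theta_2,\dots,\theta_b$ are among $\chi_1,\dots,\chi_u$.
The positive exponents then sum to at most $\sum\chi_i-\sum_{j\geq2}\theta_j\leq\kappa_\nu$.
If some $\theta_j$ equals $\chi_-$, then $\iota=1$ and every exponent of every $\overline B_i$ is at least $\log\lambda$.
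So $\chi-\theta_i\geq\log\lambda-\chi_1\geq-\kappa_\nu$.
\end{proof}

The second case is that of Example \ref{ex}, where the scale of the cutting shrinks at the stable rate.

\subsection{Counting itineraries}

\begin{lemma}\label{l_block}
Let $\eta>0$.
There are countably many sets $\cB_\beta$ of orbits, of lengths $N_\beta\geq1$, and numbers $\iota_\beta\in\{0,1\}$ such that
\begin{equation}\label{e_sum}
\sum_\beta C_1\lambda^{\iota_\beta N_\beta}e^{-\eta N_\beta}Z(\cB_\beta)\leq\frac12
\end{equation}
and the following holds.
For every ergodic $\nu$ on $\Omega$ and $\nu$-almost every $\xi$, there are an open neighborhood $O$ of $\xi$ in $\mathcal X$, an index $\beta$ and $r>0$ such that every orbit in $O$ is defined on $[0,N_\beta]$, its restriction to this interval belongs to $\cB_\beta$, and this restriction has no $r$-visit if $\iota_\beta=0$.
\end{lemma}

\begin{proof}
Fix a small $\ve>0$.
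The symbol $o_\ve(1)$ denotes quantities that depend only on $F$ and $\ve$ and tend to $0$ with $\ve$.
Choose $\Gamma\geq1$ so that all $f_a^{\pm1}$ are $\Gamma$-Lipschitz and map any set of diameter at most $\delta$ into a union of $\Gamma$ such sets, whatever $\delta$ is.

A \emph{label} $\alpha=(V,n,\delta,\kappa,\pm)$ consists of a flag from our countable set, an integer $n\geq1$, two positive rationals and a sign.
Let $K_\alpha$ be the set of $\xi\in\Omega$ with $\delta_n(\xi)>\delta$ for which the closed $\delta$-ball $\Delta$ about $\ell(\xi)$ satisfies, according to the sign:
\begin{enumerate}
\item[$(+)$] $f_{\omega_{[0,n)}}(\Delta)$ is covered by at most $e^{\kappa n}$ sets of diameter at most $\delta$;
\item[$(-)$] $f^{-1}_{\omega_{[-n,0)}}$ is $e^{\kappa n}$-Lipschitz on $\Delta$.
\end{enumerate}
Let $G_{\alpha,N}$ be the set of $\xi$ such that $V(\xi)=V(\sigma^N\xi)=V$, such that $\sigma^t\xi\in K_\alpha$ for all but at most $\ve N$ times $t\in[0,N]$, and such that
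\begin{equation}\label{e_wt}
\lambda^{\iota(V)N}J^{-1}_{\omega_{[0,N)}}\leq e^{(\ve-\kappa)N}.
\end{equation}

Given an ergodic $\nu$, take a rational $\kappa\in(\kappa_\nu,\kappa_\nu+\ve)$ and a sign provided by Lemma \ref{l_exp}.
Take $n$ large and then $\delta$ small.
By Oseledets' theorem and linear approximation, $K_\alpha$ contains a set of measure greater than $1-\ve$.
Birkhoff's theorem, \eqref{e_J} and recurrence now show that almost every $\xi$ lies in $G_{\alpha,N}$ for infinitely many $N$, where the flag of $\alpha$ is $V(\xi)$.

Put $\delta'=\delta e^{-\kappa N}\Gamma^{-\ve N-n}$.
Let $\cB_{\alpha,N}$ be the set of orbits of length $N$ for which some $\xi\in G_{\alpha,N}$ has the same letters on $[0,N)$ and
\[
\|\Lambda_V(x_N)-\ell(\sigma^N\xi)\|<\delta'/3 .
\]
We claim that the orbits in $\cB_{\alpha,N}$ ending on a given line follow at most $C_\alpha e^{(\kappa+o_\ve(1))N}$ words.

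For $\xi\in G_{\alpha,N}$, traverse $[0,N]$ forwards if the sign is $+$ and backwards if it is $-$.
At time $t$, make a long step of length $n$ if $\sigma^t\xi\in K_\alpha$ and there is room for it.
Otherwise make a single step.
There are at most $\ve N+n$ single steps, so their positions and letters can be chosen in at most $C_\alpha e^{o_\ve(1)N}$ ways.
Fix one choice.

Suppose the sign is $+$.
Divide the points $\xi$ into $C_\alpha$ classes, on each of which $\ell(\xi)$ varies by at most $\delta$.
Inductively, the members of a class share their letters on $[0,t)$, hence their flag at time $t$, and $\ell(\sigma^t\xi)$ varies on the class by at most $\delta$.
At a long step they share the next $n$ letters by Lemma \ref{l_flag}(3), and we continue after dividing the class into at most $e^{\kappa n}$ classes.
At a single step $\Gamma$ classes suffice.
So there are at most $C_\alpha e^{\kapp N}\Gamma^{\ve N+n}$ words in all.

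Suppose the sign is $-$, and let $\|\ell(\sigma^N\xi)-\ell(\sigma^N\xi')\|\leq\delta'$.
As long as this distance is at most $\delta$, the two points have the same letters in the next backward step.
The step multiplies the distance by at most $e^{\kappa n}$ or $\Gamma$.
By the choice of $\delta'$, the two words coincide.
By \eqref{e_line}, a line therefore accounts for at most $1+3C/\delta'$ words.
This proves the claim.

For small $\ve$, the claim and \eqref{e_wt} give $\lambda^{\iota(V)N}Z(\cB_{\alpha,N})\leq C_\alpha e^{\eta N/2}$.
There are countably many labels.
So \eqref{e_sum} holds for the indices $\beta=(\alpha,N)$, with $\iota_\beta=\iota(V)$, if for each $\alpha$ we keep only sufficiently large $N$.
Every point of $G_{\alpha,N}$ has a neighborhood as required, by Lemma \ref{l_flag}(2) applied at the times $0,\dots,N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_key}]
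The union of the open sets $O$ in Lemma \ref{l_block} has full measure for every ergodic measure on $\Omega$, hence for every invariant probability measure.
Let $\ve>0$.
The invariant measures form a compact set, and the measure of an open set is lower semicontinuous.
So a union $O'$ of finitely many of the sets $O$ has measure greater than $1-\ve$ for all invariant measures.
Let $r$ be the least of the corresponding radii.

If $n$ is large, every orbit $\xi$ defined on $[0,n]$ satisfies $\sigma^t\xi\in O'$ for all but at most $\ve n$ times $t\in[0,n)$.
Otherwise a limit of empirical measures would be an invariant measure on $\Omega$ giving $O'$ mass at most $1-\ve$.
Reading such an orbit from the left, we write it as a concatenation of members of the sets $\cB_\beta$ and of $j\leq\ve n$ single steps.
Its number of $r$-visits is at most $j+\sum\iota_\beta N_\beta$, the sum being over the blocks used.

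A decomposition is specified by the positions of the single steps and the ordered list of indices $\beta$.
By \eqref{e_Z} and \eqref{e_sum}, the quantity to be estimated is at most
\[
\lambda^{-k}e^{\eta n}\sum_{j\leq\ve n}\binom nj(C_1\lambda|\cA|)^j\sum_{i\geq0}2^{-i}.
\]
For small $\ve$ this is at most $Ce^{2\eta n}\lambda^{-k}$.
Enlarging $C$ covers small $n$, and $\eta$ was arbitrary.
\end{proof}

\subsection{Close approaches to the discontinuities}

Let $\mathcal N_m$ be the set of orbits of length $2m$ with $\rho_m\leq2R\lambda^{-m}$.

\begin{lemma}\label{l_near}
There are $c,C>0$ such that $Z(\mathcal N_m)\leq Ce^{-cm}$ for all $m$.
\end{lemma}

\begin{proof}
Fix a small $\ve>0$, and let $m$ be large.
Proposition \ref{p_key} with $\eta=\frac\ve4\log\lambda$ gives $r>0$ such that the orbits with at least $\ve m$ $r$-visits contribute at most $C\lambda^{-\ve m/2}$.
For any other orbit, call the times of its $r$-visits, with the letters at those times, its \emph{record}.
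The number of records is at most $M=e^{o_\ve(1)m}$.

Fix a stable line $\gamma$.
For each remaining word $w=w^-w^+$, with halves of length $m$, choose a witness: an orbit in $\mathcal N_m$ that follows $w$, ends on $\gamma$ and has fewer than $\ve m$ visits.
We may assume that $|g(x_m)|\leq C\lambda^{-m}$ for one fixed non-constant function $g$ among the $g_{a,k}$.
The point $x_m$ lies on the line $F_{w^+}^{-1}\gamma$.
The unit direction $e$ of this line belongs to $\bigcup_aL_a^{-1}C^s$, which meets $C^u$ only at $0$.
By compactness there is $\theta>0$ such that either $|dg(e)|\geq\theta$, or $dg$ has norm at least $\theta$ on every hyperplane contained in $C^u$.

\emph{First case.}
For fixed $w^+$, the points $x_m$ lie in a segment of length $C\lambda^{-m}$.
Put $\Theta=\max_a\|L_a^{-1}\|$ and $m'=\lfloor m\log\lambda/(2\log\Theta)\rfloor$.
We show that two witnesses with the same $w^+$ and the same record have the same letters on $[m-m',m)$.
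Suppose that their letters agree after time $t\geq m-m'$.
Then
\[
|F_{w_t}^{-1}(x'_{t+1})-x_t|\leq C\Theta^{m'}\lambda^{-m}<r .
\]
If $t$ is not a visit, this gives $x'_{t+1}\in F(P_{w_t})$, so $w_t'=w_t$ by injectivity.
If $t$ is a visit, the letter is in the record.
Hence this case contributes at most $CZ_m\cdot M\lambda^{-m'}\cdot Z_{m-m'}$.

\emph{Second case.}
Let $y\in Y_w$, and let $(x_t')$ be the chain following $w$ from $(y,0)$.
By \eqref{e_close}, we have $x_t'\in P_{w_t}$ except at the visits of the witness and at boundedly many times near the two ends.
So $y$, the record and boundedly many letters determine $w$.
Thus the sets $Y_w$ overlap at most $C_rM$ times.
The same holds for the sets $Y_{w^-}$, whence $\sum_{w^-}J_{w^-}^{-1}\leq C_rM$.
For fixed $w^-$, the sets $Y_w$ lie in
\[
\{y:|x_m'|\leq R,\ |g(x_m')|\leq C\lambda^{-m}\}.
\]
Here $x_m'$ ranges over an affine hyperplane with direction in $C^u$, so this set has volume at most $C\lambda^{-m}J_{w^-}^{-1}$.
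Hence this case contributes at most $C_rM^2\lambda^{-m}$.

Since $Z_n\leq e^{o(n)}$, both contributions decay exponentially if $\ve$ is small.
\end{proof}

Given an integer $H\geq1$, a \emph{bad interval} of an orbit of length $n$ is an interval $[t-m,t+m]\subset[0,n]$ with $m\geq H$ and $\rho_t\leq2R\lambda^{-m}$.
Let $\mathcal D_n$ be the set of orbits of length $n$ whose bad intervals cover at least $n/4$ integers.

\begin{lemma}\label{l_bad}
If $H$ is large, then $Z(\mathcal D_n)$ decays exponentially.
\end{lemma}

\begin{proof}
By Vitali's covering lemma, an orbit in $\mathcal D_n$ has $j\leq n/2H$ disjoint bad intervals whose radii sum to at least $n/28$.
For a fixed family of intervals, apply \eqref{e_Z}, using Lemma \ref{l_near} on the intervals and $Z_k\leq Ce^{ck/100}$ between them.
This gives the bound $C^{j+1}e^{cn/100-cn/28}$, with $C$ independent of $H$.
There are at most $\binom{n+1}{2j}$ families of $j$ intervals.
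The sum over $j\leq n/2H$ decays exponentially when $H$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm_B}}

Fix $H$ as in Lemma \ref{l_bad}.
For a finite or infinite sequence $\omega$, the \emph{depth} $k_t$ is the least $k\geq1$ such that every bounded chain following $\omega_{[t-k,t+k)}$ has $x_t\in P_{\omega_t}$.
It is $\infty$ if there is no such $k$.
A finite depth is determined by $\omega_{[t-k_t,t+k_t)}$.
By \eqref{e_close}, an orbit following $\omega$ on $[t-m,t+m)$ satisfies
\begin{equation}\label{e_depth}
\rho_t\leq2R\lambda^{-m}\quad\text{if } 1\leq m<k_t .
\end{equation}

A \emph{bridge} of length $n\geq1$ is a word $w=\omega_{[-H,n+H)}$ with
\[
k_t\leq H+\min\{t,n-t\}\quad\text{for } 0\leq t\leq n .
\]
Its weight is $\mathsf g(w)=J_{\omega_{[0,n)}}^{-1}$.
Every bounded chain following a bridge is an orbit on $[0,n]$.
A \emph{cut} of the bridge is a time $0<\tau<n$ with $k_t\leq H+|t-\tau|$ for all $0\leq t\leq n$.
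At a cut, a bridge splits into two bridges overlapping in $2H$ letters.
Conversely, two bridges overlapping in this way join to a bridge, whose cuts are the junction and the cuts of the two parts.

Form a graph whose vertices are the words of length $2H$.
Its edges are the bridges without cuts, each leading from its first $2H$ letters to its last $2H$ letters.
By the previous paragraph, bridges correspond bijectively to finite paths.

\begin{lemma}\label{l_graph}
\begin{enumerate}[\rm(1)]
\item
The total weight of the bridges of length $n$ is bounded in $n$.
\item
The total weight of the edges of length $n$ decays exponentially.
\item
For almost every $x\in D_\infty$, the itinerary of $x$ is, from some time on, spelled by an infinite path.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For bridges $w$ of length $n$ with given end vertices, the sets $Y_w$ are disjoint, because the corresponding chains are orbits on $[0,n]$.
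Their volumes are comparable to $\mathsf g(w)$.

(2) For an edge of length $n$, take the chain with $z_{-H}=0$ and $y_{n+H}=0$.
On $[0,n]$ it is an orbit, and it ends on a stable line that depends only on the terminal vertex.
Let $2H\leq\tau\leq n-2H$.
Since $\tau$ is not a cut, some $t$ satisfies
\[
|t-\tau|<k_t-H\leq\min\{t,n-t\}.
\]
This forces $H\leq t\leq n-H$.
By \eqref{e_depth}, the interval with center $t$ and radius $\max\{k_t-H,H\}$ is bad, and it contains $\tau$.
For large $n$ the orbit therefore lies in $\mathcal D_n$, and Lemma \ref{l_bad} applies.

(3) Put $m=\lfloor t/10\rfloor$.
By \eqref{e_Z} and \eqref{e_depth}, the set of $x\in D_\infty$ with $k_t>m$ has measure at most $CZ_{t-m}Z(\mathcal N_m)$, which is summable in $t$.
So, for almost every $x$, we have $k_t\leq t/10$ for all $t\geq t_0(x)$.
Similarly, its orbit of length $n$ lies outside $\mathcal D_n$ for large $n$.

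Suppose that $\tau\in[n/4,3n/4]$ and $k_t>H+|t-\tau|$ for some $t\geq t_0$.
Then $t<5n/6$, and the interval with center $t$ and radius $k_t-1$ is bad and contains $\tau$.
For large $n$ this cannot happen for all such $\tau$.
Hence infinitely many $\tau$ satisfy $k_t\leq H+|t-\tau|$ for all $t\geq t_0$.
Between any two large times of this kind, the itinerary is a bridge.
\end{proof}

We use two standard results.
\begin{enumerate}
\item[(G)] (Mauldin and Urba\'nski \cite[Chapter 2]{mu}.)
Consider the one-sided path space of a strongly connected graph with finitely many vertices and countably many edges.
Suppose that $\Phi$ varies by at most $C\theta^j$ on cylinders of length $j\geq1$, with $\theta<1$, and that $\sum_e\sup_{[e]}e^{-\Phi}<\infty$.
Then there are $\mathsf P\in\R$ and an ergodic invariant probability measure $\nu$, with H\"older logarithmic Jacobian, such that $\nu[e_1\cdots e_j]\asymp\exp(-j\mathsf P-S_j\Phi)$.
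Here $S_j\Phi$ is the Birkhoff sum at any point of the cylinder.
\item[(Y)] (Young \cite{y1,y2}.)
Consider a tower over a full shift carrying an invariant probability measure with H\"older logarithmic Jacobian.
If the heights have an exponential tail and greatest common divisor one, then correlations of H\"older functions with bounded functions decay exponentially, with a constant proportional to the product of the norms.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm_B}]
Consider a strongly connected component of the graph that contains an edge.
Let $\Phi$ be the sum of $\varphi$ along the first edge of a path.
By \eqref{e_J} and Lemma \ref{l_graph}(2), (G) applies and gives
\begin{equation}\label{e_gibbs}
\nu[e_1\cdots e_j]\asymp e^{-j\mathsf P}\,\mathsf g(e_1\cdots e_j).
\end{equation}
The edge length has a finite mean $K$.
The paths with $j$ edges and length at most $2Kj$ carry at least half of $\nu$.
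Lemma \ref{l_graph}(1) then gives $e^{j\mathsf P}\leq Cj$, so $\mathsf P\leq0$.

If $\mathsf P=0$, extend $\nu$ to two-sided paths and spread it along the edges.
This gives an ergodic invariant probability measure $\bar\nu$ on $\cA^\Z$.
All depths are almost surely finite, so $F\circ\pi=\pi\circ\sigma$ almost everywhere, and $\mu=\pi_*\bar\nu$ is ergodic for $F$.
Let $\mu_1,\dots,\mu_q$ be the measures obtained in this way.

\emph{Regularity and basins.}
By Lemma \ref{l_graph}(3), almost every $x\in D_\infty$ follows, from some time $\tau$ on, a path in a single component.
Fix $\tau$ and the component.
The points whose path begins with $e_1\cdots e_j$ have Lebesgue measure at most
\[
C_\tau\,\mathsf g(e_1\cdots e_j)\leq C_\tau'e^{j\mathsf P}\nu[e_1\cdots e_j].
\]
If $\mathsf P<0$, summing over paths and letting $j\to\infty$ shows that these points form a null set.
If $\mathsf P=0$, the distribution of the path is absolutely continuous with respect to $\nu$.

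Hence, for almost every $x$, some $F^\tau(x)$ has the same itinerary as a point satisfying the theorems of Birkhoff and Oseledets for some $\mu_i$.
The two orbits are asymptotic by \eqref{e_close}, and they have the same derivatives.
So $x\in B(\mu_i)$.

\emph{The SRB property.}
Let $\mathsf P=0$ and condition $\nu$ on the past edges.
The conditional law of the future again satisfies \eqref{e_gibbs}.
The point $\pi(\omega)$ lies on the unstable hyperplane $W=\lim_kF_{\omega_{[-k,0)}}(\R^u\times\{0\})$.
For a bridge $w$ of length $n$ continuing this past, consider the points of $W$ whose chain along $w$ has $|y_{n+H}|\leq1$.
By \eqref{e_J}, they form a set of volume comparable to $\mathsf g(w)$.
As in Lemma \ref{l_graph}(1), these sets have bounded overlap.
By \eqref{e_close}, each lies within $2R\lambda^{-n}$ of every $\pi(\omega)$ whose future begins with $w$.
For compact $X\subset W$ we get
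\[
\Pr(\pi(\omega)\in X,\ \text{an edge ends at time } n)\leq C\,\Leb_W\{\mathrm{dist}(\cdot,X)\leq2R\lambda^{-n}\}.
\]
The times at which edges end have density $1/K$ almost surely.
Averaging over $n$ gives $\Pr(\pi(\omega)\in X)\leq CK\,\Leb_W(X)$.
So $\mu$ is an SRB measure.

\emph{Mixing.}
By \eqref{e_gibbs}, the conditional probability of an allowed edge $e$, given the previous edges, is comparable to $\mathsf g(e)$.
Fix a vertex of the component.
The probability of avoiding it during $j$ edges is then at most $C\theta^j$ for some $\theta<1$.
By Lemma \ref{l_graph}(2), the probability that $j$ edges have total length above $n$ is at most $C^je^{-cn}$.
Taking $j$ to be a small multiple of $n$, we see that the length of the first loop at this vertex has an exponential tail.

The loops form a full shift.
Let $p$ be the greatest common divisor of their lengths.
Then (Y) applies to the $p$-th iterate of the tower map on the levels divisible by $p$.
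Let $\mu'$ be the corresponding normalized part of $\mu$.
For a H\"older function $\psi$, the function $\psi\circ\pi$ is approximated, with error exponentially small in $k$, by a function of $\omega_{[-pk,pk)}$.
After composition with $\sigma^{pk}$, the latter is a function on the one-sided tower with H\"older norm at most $C^k\|\psi\|_\infty$.
Taking $k$ to be a small multiple of $n$ shows that the correlations of $(F^p,\mu')$ at time $n$ are exponentially small.
\end{proof}

\section{Planar maps with a positive exponent}

Now let $F$ be any injective piecewise affine map in $\R^2$.
Let $K_n$ be the largest number of the sets $\overline P_w$, $|w|=n$, that contain a common point.
Let $K_n'$ be the same number for the sets $F_w(\overline P_w)$.
For homeomorphisms the next lemma is in \cite{bu09}.

\begin{lemma}\label{l_mult}
$K_n\leq e^{o(n)}$ and $K_n'\leq e^{o(n)}$.
\end{lemma}

\begin{proof}
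Fix $k$ and a point $p$.
For $|w|=n$ with $p\in\overline P_w$, let $S_w$ be the open tangent sector of $F_w(P_w)$ at $q=F_w(p)$.
If $|v|=k$ and $p\in\overline P_{wv}$, then $S_w$ meets the open tangent sector of $P_v$ at $q$.
There are at most two such $v$, unless $q$ is one of the finitely many vertices of the polygons $P_v$.

At such a vertex the sectors $S_w$ are disjoint, by injectivity.
A sector with more than one extension contains a boundary ray of the sector of some $P_v$.
So the number of these sectors is bounded in terms of $k$.
Thus $K_{n+k}\leq2K_n+C_k$, and the growth rate of $K_n$ is at most $k^{-1}\log2$.
The same argument applies to $F^{-1}$.
\end{proof}

\subsection{Limits of segments}

Fix $\chi>0$.
Choose $k$ with $k\chi\geq\log K_k+3$; we may assume $K_k\geq1$, since otherwise $D_\infty$ is empty.
By compactness there is $\ve>0$ such that a segment shorter than $\ve$ meets at most $K_k$ of the $P_w$ with $|w|=k$.

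Let $x$ be uniformly distributed on a segment $W_0\subset\bigcup\overline P_a$ with unit direction $v$.
As long as $x$ has an itinerary $\omega$, put
\[
W_t^a=\overline{W_t\cap P_a},\qquad W_{t+1}=F_{\omega_t}(W_t^{\omega_t}),\qquad i_t=\log\frac{|W_t|}{|W_t^{\omega_t}|},
\]
where $|W|$ denotes length.
With $b=k\log|\cA|$, define
\[
I_t=i_t+\dots+i_{t+k-1}=\log\frac{|W_t|}{|F^{-1}_{\omega_{[t,t+k)}}W_{t+k}|},\qquad
\Psi_t=1_{\{|W_t|\geq\ve\}}\min\{I_t,b\}.
\]
These variables are set to $0$ when the orbit stops too early.

The states $(\omega_t,W_t,(W_t^a)_a)$ lie in a compact space if we allow segments to be points or empty.
Let $\mathcal Y$ be the compact set of two-sided sequences of states such that:
\begin{enumerate}[$\bullet$]
\item
the segments $W_t^a\subset W_t\cap\overline P_a$ overlap in zero length;
\item
$W_{t+1}=F_{\omega_t}(W_t^{\omega_t})\neq\emptyset$, and $P_w\neq\emptyset$ for each finite subword $w$.
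\end{enumerate}
The same formula defines $\Psi_0$ on $\mathcal Y$, and it is upper semicontinuous.
Let $\mathcal F_t$ be generated by the states before time $t$ together with $W_t$ and $(W_t^a)_a$.
Let $\mathcal M$ be the set of invariant probability measures on $\mathcal Y$ such that
\begin{equation}\label{e_markov}
|W_0|\Pr(\omega_0=a\mid\mathcal F_0)=|W_0^a|\qquad(a\in\cA).
\end{equation}
This identity can be tested on continuous functions, so $\mathcal M$ is compact.
Hence so is $\mathcal M_1=\{\nu\in\mathcal M:\int\Psi_0\,d\nu\geq1\}$.
Invariant sets are $\mathcal F_0$-measurable up to null sets, so almost all ergodic components of a member of $\mathcal M$ belong to $\mathcal M$.

\begin{lemma}\label{l_emp}
For almost every $x\in W_0\cap D_\infty$ with $\limsup\frac1n\log\|DF^n(x)v\|>\chi$, the empirical measures of its sequence of states accumulate on $\mathcal M_1$.
\end{lemma}

\begin{proof}
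Let $\psi_t$ be a fixed continuous function of finitely many recent $\mathcal F_t$-measurable coordinates.
The variables $\psi_t\cdot(|W_t|1_{\{\omega_t=a\}}-|W_t^a|)$ are bounded martingale differences.
The strong law, applied to a countable dense family of such functions, shows that almost surely every accumulation measure lies in $\mathcal M$.

If $W_t$ meets $N$ of the $P_w$ with $|w|=k$, then $\Pr(I_t>c\mid\mathcal F_t)\leq Ne^{-c}$ for all $c\geq0$.
Hence
\[
I_t-\Psi_t\leq1_{\{|W_t|<\ve\}}I_t+(I_t-b)^+
\]
has conditional expectation at most $\log K_k+2$, and bounded second moment.
The strong law along each residue class modulo $k$ gives
$\limsup\frac1n\sum_{t<n}(I_t-\Psi_t)\leq\log K_k+2$ almost surely.
On the other hand,
\[
\sum_{t<n}i_t=\log\|DF^n(x)v\|+\log|W_0|-\log|W_n|,
\]
and $|W_n|$ is bounded above.
So $\limsup\frac1n\sum_{t<n}I_t\geq k\chi$ at the points in question.
Thus $\limsup\frac1n\sum_{t<n}\Psi_t\geq1$, and upper semicontinuity completes the proof.
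\end{proof}

\subsection{Proof of Theorem \ref{thm_C}}

Call an open set $U$ of non-degenerate segments \emph{absorbing} if there are an SRB measure $\mu$ and $c>0$ such that $|W\cap B(\mu)|\geq c|W|$ for all $W\in U$.

\begin{lemma}\label{l_abs}
If $\nu\in\mathcal M$ is ergodic and $\int\Psi_0\,d\nu>0$, then $W_0$ almost surely belongs to an absorbing set.
\end{lemma}

\begin{proof}
Since $|W_1|>0$ implies $|W_0|>0$, ergodicity shows that all $W_t$ are almost surely non-degenerate.
By \eqref{e_markov}, the process of letters has entropy
\[
h\geq H(\omega_0\mid\mathcal F_0)=\int i_0\,d\nu>0.
\]
The nested segments $F^{-1}_{\omega_{[0,n)}}W_n$ have lengths $|W_0|\exp(-\sum_{t<n}i_t)$, so they shrink to a point $x$.
By \eqref{e_markov}, the uniform measures on them form a martingale.
Hence, given $\mathcal F_0$, the point $x$ is uniformly distributed on $W_0$.
Since $\frac1n\log|W_n|\to0$ in probability, the exponent in the direction of $W_0$ is $\int i_0\,d\nu>0$.

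Let $\omega^+=\omega_{[0,\infty)}$ and $S(\omega)=\bigcap_n\overline P_{\omega_{[0,n)}}$.
For finitely many open convex sets with a common point, closure commutes with intersection, so $x\in S(\omega)$.
The convex set $S(\omega)$ has bounded images, so it contains no segment parallel to $W_0$.
It is therefore a point or a segment transverse to $W_0$.

Birkhoff's theorem gives
\begin{equation}\label{e_smb}
-\frac1n\log\Pr(\omega_{[-n,0)}\mid\omega^+)\to h\quad\text{almost surely}.
\end{equation}
At most $K_n'$ words $\omega_{[-n,0)}$ are compatible with a given value of $x$.
By Lemma \ref{l_mult}, the conditional law of $x$ given $\omega^+$ therefore has no atoms.
So $S(\omega)$ is almost surely a segment with $x$ in its relative interior.

If $S(\omega)$ lies in a side of $P_{\omega_0}$, then $x$ is the intersection of $W_0$ with one of finitely many lines transverse to it.
This has probability zero.
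Otherwise the relative interior of $S(\omega)$ lies in $P_{\omega_0}$.
Since $F_{\omega_0}S(\omega)\subset S(\sigma\omega)$, almost surely all its interior points lie in $D_\infty$ and have itinerary $\omega^+$.
In particular, the law $\mu$ of $x$ is invariant and ergodic for $F$.

Given $\omega^+$, the segments $F_{\omega_{[-n,0)}}S(\sigma^{-n}\omega)\subset S(\omega)$ have disjoint interiors for distinct past words, by injectivity.
At most $Ce^{nh/2}$ of them are longer than $e^{-nh/2}$.
By \eqref{e_smb}, the probability of these tends to zero.
Hence the exponent along $S(\omega)$ is negative, and $\mu$ is an SRB measure.
The interior points of $S(\omega)$ are asymptotic to $x$ and have the same derivatives, so they almost surely lie in $B(\mu)$.

Fix a typical value $W$ of $W_0$, and take coordinates in which it lies on the first axis.
Through almost every $x\in W$ there passes a transverse open segment in $B(\mu)$ as above.
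Distinct points $x$ have distinct itineraries, since $S(\omega)$ meets $W$ only once.
So these segments are disjoint.
Choose $\delta>0$ and a compact set $X$ of positive length in the interior of $W$ such that, for $x\in X$, the segment contains $\{(x+\theta(x)t,t):|t|\leq\delta\}$ for some $\theta(x)$.
Disjointness gives $|\theta(x)-\theta(x')|\leq|x-x'|/\delta$.
Hence every segment $W'$ close to $W$ meets all these segments, and the resulting map $X\to W'$ shrinks distances by a factor of at most two.
So $|W'\cap B(\mu)|\geq|X|/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C}]
By Lemma \ref{l_abs} and the ergodic decomposition, each $\nu\in\mathcal M_1$ satisfies $\nu(W_0\in U)>0$ for some absorbing set $U$.
This is an open condition on $\nu$.
By compactness, finitely many absorbing sets $U_1,\dots,U_q$ suffice.
Their SRB measures $\mu_1,\dots,\mu_q$ depend only on $F$ and $\chi$.

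Let $W_0$ and $x$ be as in Lemma \ref{l_emp}.
For some $j$, we have $W_n\in U_j$ for infinitely many $n$.
The segments $F^{-1}_{\omega_{[0,n)}}W_n$ shrink to $x$, and $F^n$ is affine on their interiors.
So for these $n$ a fixed positive proportion of each of them lies in $B(\mu_j)$.
By Lebesgue's density theorem, almost every such $x$ belongs to $B(\mu_j)$.

Finally, if $\limsup\frac1n\log\|DF^n(x)\|>\chi$, the same inequality holds for one of the two coordinate vectors.
Fubini's theorem, applied to horizontal and to vertical segments, completes the proof.
\end{proof}

\end{document}
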